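# Adiabatic Limit and Threshold Bound States of Quiver Gauge Theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quiver and a dimension vector define a gauged quantum mechanics with eight supercharges. We prove that, with no masses and no Fayet–Iliopoulos parameters, its number of square integrable ground states is a coefficient of the Kac polynomial. For a quiver without loops this is a Kac–Moody root multiplicity. In particular, $k$ D0-branes and $N$ D4-branes have exactly one threshold bound state for all $k,N\ge1$.

**Contents.** 1. Introduction. 2. Preliminaries. 3. The Witten Laplacian. 4. Several intermediate results. 5. Proof of main theorem. 6. Small coupling. 7. Adiabatic limit. 8. A Hardy inequality.

## 1. Introduction

A threshold bound state is an $L^2$ eigenfunction at the bottom of the continuous spectrum. Such states are hard to count, because the Dirac operator that annihilates them is not Fredholm. Witten [Wi] observed that string dualities predict their number in certain gauge theories. Two predictions concern theories with matter.

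* The D0–D4 system [BD] should have one bound state for each number of D0-branes. These are the Kaluza–Klein modes of the M5-brane tensor multiplet.
* D0-branes at an ADE singularity [DM] should have bound states that fill out the Kaluza–Klein modes of the ADE gauge multiplet [Do].

Both systems are quiver theories. Take a finite quiver, with loops and multiple arrows allowed, and a dimension vector $d\neq0$. Put
$$G=\prod_vU(d_v),\qquad E=\bigoplus_{v\to v'}\operatorname{Hom}(\mathbb C^{d_v},\mathbb C^{d_{v'}}),\qquad R=\mathbb H\otimes_{\mathbb C}E .$$
Give $\mathfrak g$ the inner product $-\sum_v\varkappa_v\operatorname{tr}(\xi_v\xi'_v)$, with arbitrary $\varkappa_v>0$. To include flavours, we allow one vertex with $d_v=1$ to be *frozen*, meaning that its factor $U(1)$ is omitted from $G$. The Hamiltonian acts on $G$-equivariant spinor valued functions of $(x,q)\in\mathfrak g^5\oplus R$:
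$$H=-\Delta+\sum_{i<j}|[x_i,x_j]|^2+\sum_i|x_iq|^2+|\mu(q)|^2+2\mathrm i\,\widehat{\mathcal M(x,q)}. \tag{1.1}$$
Here $\mu$ is the hyperkähler moment map, and the last term is the Yukawa coupling (see Section 2).

Some fields are free and must be removed. Let $G^\circ$ be $G$ modulo the scalars, or $G$ itself if a vertex is frozen. Let $g$ be the number of loops at vertices with $d_v>0$. Let $R^\circ$ be the orthogonal complement of the subspace $\mathbb H^g\subset R$ formed by their trace parts.

**Definition 1.1.** The space $\mathcal K_d$ of threshold bound states is the $L^2$-kernel of (1.1) for the pair $(G^\circ,R^\circ)$.

Sethi and Stern treated one D0-brane and one D4-brane by an index computation [SS1]. They also proved that ground states are rotation invariant [SS3]; see also [HH]. The quiver with one vertex and one loop gives the BFSS model. Its $SU(2)$ case was studied in [Yi, SS2], and uniqueness of the bound state for all $SU(N)$ was recently established in [OAI]. We claim no novelty for that quiver and do not use these results.

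With nonzero Fayet–Iliopoulos parameters there are equivariant index computations [KKKLL] and theorems on $L^2$ harmonic forms of smooth quiver varieties [Hi, DR]. These concern different operators. To our knowledge, both predictions above have remained open for (1.1).

The purpose of this paper is to compute $\dim\mathcal K_d$ for every quiver. Let $A_d(u)$ be the Kac polynomial [Kac], which counts the absolutely indecomposable representations of dimension $d$ over a field with $u$ elements.

**Theorem 1.2.** *The dimension of $\mathcal K_d$ is the coefficient of $u^g$ in $A_d(u)$.*

**Corollary 1.3.** *If the quiver has no loops, then $\dim\mathcal K_d$ is the multiplicity of $d$ as a root of the associated Kac–Moody algebra. For an affine ADE quiver with $r+1$ vertices, it is $1$ for a positive real root, $r$ for a positive imaginary root, and $0$ otherwise.*

**Corollary 1.4.** *For all $k,N\ge1$, the $U(k)$ theory with one traceless adjoint and $N$ fundamental hypermultiplets has exactly one normalizable ground state.*

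Our starting point is the method of Dai and Liu [DL]. On the total space of a vector bundle they split off the Gaussian kernel of a fibrewise Witten–Dirac operator, and they show that only the operator on the base survives the adiabatic limit. We apply this to the normal bundles of the regions where the branes separate into clusters. The base is then another quiver theory.

We first confine the system by a quadratic Witten deformation. This is a version with matter of the mass deformations of [BMN, KP]. The idea of counting bound states by a mass deformation goes back to [PR, KS]. At small coupling the deformed kernel is counted by one side of Hua's formula for $A_d$. At large coupling the adiabatic limit exhibits the kernel as a symmetric algebra, which gives the other side. This is an analytic counterpart of cohomological integrality [Dav].

Two difficulties arise. First, the effective operator on the base could contain a potential or a Berry connection. For the $SU(2)$ BFSS model this was analysed in [FGHHY]. Here we must exclude both along the singular cones $\mu^{-1}(0)$. Second, a state could spread over the scales between the size of a bound state and the size of the trap. We rule this out with a global Hardy inequality for odd states, obtained from a commutator identity in the spirit of [DF, Hi]. In this way no analysis on singular quiver varieties is needed.

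Section 2 fixes the algebra, and Section 3 introduces the Witten Laplacian. Section 4 states three intermediate theorems, from which the main results are deduced in Section 5. Sections 6–8 prove them.

## 2. Preliminaries

### 2.1. Clifford multiplication

Let $W$ be a Euclidean space with an orthogonal complex structure $I$, and let $\mathcal F=\Lambda(W,I)$ be its complex exterior algebra. The operators $c(e)=e\wedge+\,\iota_e$ are self-adjoint, with $c(e)^2=|e|^2$. For a skew endomorphism $A$ put
$$\hat A=\tfrac14\sum_\nu c(Ae_\nu)c(e_\nu).$$
This is the spin representation. On $\mathfrak{su}(W,I)$ it is the natural action on $\mathcal F$.

If $A$ is invertible, the lowest eigenvalue of $2\mathrm i\hat A$ is $-\frac12\operatorname{tr}|A|$, and it is simple. We call its eigenline the *vacuum* of $A$. Write $\operatorname{sgn}A=A|A|^{-1}$. Expectations in the vacuum satisfy
$$\langle \mathrm i\widehat{A'}\rangle=\tfrac14\operatorname{tr}(A'\operatorname{sgn}A),\qquad \operatorname{Im}\langle c(e)c(e')\rangle=\pm\langle(\operatorname{sgn}A)e,e'\rangle. \tag{2.1}$$
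If $A$ commutes with $I$, the vacuum is the top exterior power of one eigenspace of $I\operatorname{sgn}A$.

Let $\Gamma:V\to W$ be a linear isometry, and put $\mathcal D=-\mathrm i\sum c(\Gamma e_\nu)\partial_\nu$. Then $\mathcal D^2=-\Delta$. For a smooth map $\vartheta:V\to W$,
$$\{\mathcal D,c(\vartheta)\}=-2\mathrm i\,\partial_{\Gamma^*\vartheta}-\mathrm i\operatorname{div}(\Gamma^*\vartheta)+2\mathrm i\,(d\vartheta\,\Gamma^*-\Gamma\,d\vartheta^*)^\wedge . \tag{2.2}$$
The operator $\mathcal D+c(\vartheta)$ is elliptic. By finite propagation speed, it and its square are essentially self-adjoint on $C_c^\infty$.

### 2.2. The supercharges

Here and in Sections 3 and 8, $G$ is any compact Lie group with an invariant inner product on $\mathfrak g$. The space $R$ is any Euclidean left $\mathbb H$-module on which $G$ acts by $\mathbb H$-linear isometries. Let $\mathbf j_0=1,\mathbf j_1,\mathbf j_2,\mathbf j_3$ be the quaternion units, and put $\langle\mu_A(q),\xi\rangle=\frac12\langle\mathbf j_A\xi q,q\rangle$ for $A=1,2,3$.

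Let $S=\mathbb H^2$, and let $\gamma_1,\dots,\gamma_5\in M_2(\mathbb H)$ be anticommuting Hermitian involutions. We choose signs so that
$$I:=\gamma_1\gamma_2\gamma_3=\gamma_4\gamma_5 .$$
Products of two or three distinct $\gamma_i$ are skew. Set
$$V=\mathfrak g^5\oplus R,\qquad W=(\mathfrak g\otimes S)\oplus(S\otimes_{\mathbb H}R),\qquad \mathcal H=L^2(V,\mathcal F)^G,$$
where $\langle\epsilon\otimes q,\epsilon'\otimes q'\rangle=\langle q,\epsilon^\dagger\epsilon'q'\rangle$. For $\epsilon\in S$ and $z=(x,q)\in V$ define
$$\Gamma_\epsilon z=\sum_i x_i\otimes\gamma_i\epsilon+\epsilon\otimes q,$$
$$\beta(z)=\sum_{i<j}[x_i,x_j]\otimes\gamma_i\gamma_j\epsilon+\sum_{A=1}^3\mu_A(q)\otimes\epsilon\,\mathbf j_A-\sum_i\gamma_i\epsilon\otimes x_iq .$$
For $|\epsilon|=1$ and $\Gamma=\Gamma_\epsilon$, the supercharge at coupling $t>0$ is
$$Q_t=\mathcal D+t\,c(\beta).$$
A unitary dilation by the factor $t^{1/3}$ identifies $Q_t$ with $t^{1/3}Q_1$.

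Let $\mathcal M(z)$ be the skew endomorphism of $W$ whose diagonal block on $S\otimes_{\mathbb H}R$ is $-\sum\gamma_i\otimes x_i$ and which satisfies
$$\mathcal M(z)(\xi\otimes\epsilon')=-\Gamma_{\epsilon'}(\xi z)\qquad(\xi\in\mathfrak g,\ \epsilon'\in S). \tag{2.3}$$
Finally put $n_i=\epsilon^\dagger\gamma_i\epsilon\in\mathbb R$ and $\phi=\phi(z)=\sum n_ix_i\in\mathfrak g$.

**Lemma 2.1.** *The function $|\beta|^2$ is the scalar potential in (1.1), and*
$$\Gamma^*\beta(z)=-\phi z,\qquad d\beta\,\Gamma^*-\Gamma\,d\beta^*=\mathcal M(z)-\phi . \tag{2.4}$$
*Consequently, for every unit $\epsilon$, we have $Q_t^2=-\Delta+t^2|\beta|^2+2\mathrm it\widehat{\mathcal M}$ on $\mathcal H$.*

*Proof.* We use two facts: $\epsilon\epsilon^\dagger=\frac12(1+\sum n_i\gamma_i)$, and the eight vectors $\gamma_i\epsilon$, $\epsilon\,\mathbf j_A$ ($A\geq1$) are an orthonormal basis of $S$.

The first identity in (2.4) follows from the skewness of triple products. We check the second block by block.

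* On $S\otimes_{\mathbb H}R$ the left side is $-\sum\{\gamma_i,\epsilon\epsilon^\dagger\}\otimes x_i=-\sum(\gamma_i+n_i)\otimes x_i$.
* The mixed block sends $\xi\otimes\epsilon'$ to $-\epsilon'\otimes\xi q$, as one sees by expanding $\epsilon'$ in the basis above.
* On $\mathfrak g\otimes S$ it is $-\sum_j\operatorname{ad}x_j\otimes(P_j+P_j^T)$, where
$$P_j=\sum_{k\ne j}\gamma_k\gamma_j\epsilon\,(\gamma_k\epsilon)^T=-\tfrac12\gamma_j\Big(1-\sum n_i\gamma_i\Big)+[\epsilon\epsilon^T,\gamma_j].$$
Here $T$ is the real transpose. Thus $P_j+P_j^T=n_j-\gamma_j$.

In $|\beta|^2$, the cross terms between two commutators vanish by skewness and the Jacobi identity. For $i<j$ let $\mathbf u=\epsilon^\dagger\gamma_i\gamma_j\epsilon\in\operatorname{Im}\mathbb H$. The remaining cross terms are $\langle\mathbf u[x_i,x_j]q,q\rangle+2\langle x_iq,\mathbf ux_jq\rangle=0$.

The formula for $Q_t^2$ follows from (2.2), since $\operatorname{div}(\phi z)=0$ and $\partial_{\xi z}\Psi=\hat\xi\Psi$ for equivariant $\Psi$. ∎

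Thus $H=Q_1^2$. We write $\mathcal K=\ker Q_1$. The lemma also gives
$$\|\nabla\Psi\|^2+t^2\||\beta|\Psi\|^2\le\|Q_t\Psi\|^2+Ct\,\|\Psi\|\,\||z|\Psi\| . \tag{2.5}$$

The group $\mathrm{Spin}(5)$ rotates $x$, fixes $q$, and acts on $S$. It commutes with $G$ and with $Q_t^2$. Let $\Omega_{ij}$ be the infinitesimal rotation taking $e_i$ to $e_j$. Its lift to $S$ is $\sigma(\Omega_{ij})=-\frac12\gamma_i\gamma_j$. The generators on $\mathcal H$ are $\mathcal L_\Omega=\widehat{\sigma(\Omega)}-\partial_{\Omega x}$.

We call the eigenvalues of $J=-\mathrm i\mathcal L_{\Omega_{45}}$ *degrees*. The subgroup $\mathrm{Spin}(3)$ rotating $x_1,x_2,x_3$ acts through $SU(W,I)$. Hence the central element $-1$ acts as the parity of $\mathcal F$. So the odd states are exactly those with half-odd-integer weights.

Write $\operatorname{Av}$ for the mean over an orthonormal basis of spinors $\epsilon$ consisting of eigenvectors of $\gamma_4$. For $A\in M_2(\mathbb H)$ we have
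$$\operatorname{Av}\epsilon\epsilon^T=\tfrac18,\qquad \operatorname{Av}\epsilon\epsilon^\dagger=\tfrac12,\qquad \operatorname{Av}\epsilon^\dagger A\epsilon=\tfrac18\operatorname{tr}_{\mathbb R}A .$$
The next identity is of the kind used in [SS3, HH].

**Lemma 2.2.** *For $\Omega\in\mathfrak{so}(5)$ put $\Xi z=\Gamma_\epsilon(\Omega x,0)+\sigma(\Omega)\epsilon\otimes q$. Then*
$$\operatorname{Av}\{Q_t,c(\Xi z)\}=2\mathrm i\mathcal L_\Omega .$$

*Proof.* The averages above give $\operatorname{Av}\langle\beta,\Xi z\rangle=0$ and $\operatorname{Av}\Gamma^*\Xi z=(\Omega x,0)$. Since $\sum_{i,k}\langle\Omega e_i,e_k\rangle\gamma_k\gamma_i=4\sigma(\Omega)$, they also give $\operatorname{Av}\Xi\Gamma^*=\frac12\sigma(\Omega)$ on both summands of $W$. Now apply (2.2). ∎

### 2.3. Kac polynomials

For partitions $\lambda,\lambda'$ put $\langle\lambda,\lambda'\rangle=\sum_{i,j}\min(\lambda_i,\lambda'_j)$. If $\lambda$ has $m_k$ parts equal to $k$, put $b_\lambda=\prod_k\prod_{j=1}^{m_k}(1-u^{-j})$. Define
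$$h_d(u)=\sum_{(\lambda^v):\,|\lambda^v|=d_v}\ \frac{\prod_{v\to v'}u^{\langle\lambda^v,\lambda^{v'}\rangle}}{\prod_vu^{\langle\lambda^v,\lambda^v\rangle}\,b_{\lambda^v}} .$$
Hua's formula ([Hua]; see also [HLR]) states that
$$\sum_dh_d(u)\,\tau^d=\operatorname{Exp}\Big(\sum_{d\ne0}\frac{A_d(u)}{u-1}\,\tau^d\Big). \tag{2.6}$$
We expand in powers of $u^{-1}$. The injective map $\operatorname{Exp}$ sends $\sum a_{m,d}u^m\tau^d$ to $\prod(1-u^m\tau^d)^{-a_{m,d}}$. It takes the character of a graded vector space to that of its symmetric algebra.

## 3. The Witten Laplacian

From now on $\epsilon$ is a unit eigenvector of $\gamma_4$.

**Definition 3.1.** Let
$$f=-|x_1|^2-|x_2|^2-|x_3|^2+\tfrac12(|x_4|^2+|x_5|^2+|q|^2).$$
The Witten–Dirac operator is $D_t=Q_t+c(\Gamma_{I\epsilon}\nabla f)$.

**Lemma 3.2.** *Let $I_0$ be $-2I$ on $\mathfrak g\otimes S$ and $I$ on $S\otimes_{\mathbb H}R$. On $\mathcal H$,*
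$$D_t^2=Q_t^2+|\nabla f|^2-12t\langle[x_1,x_2],x_3\rangle+2\mathrm i\widehat{I_0}-2\mathrm i\,\partial_{\Omega_{45}x}. \tag{3.1}$$
*In particular, $D_t^2$ is independent of $\epsilon$ and commutes with $J$ and $\mathrm{Spin}(3)$.*

*Proof.* Since $I$ anticommutes with $\gamma_4$, we have $\epsilon^\dagger I\epsilon=0$ and $\Gamma_\epsilon^*\Gamma_{I\epsilon}z=(\Omega_{45}x,0)$. This gives the first order term in (2.2).

The skew endomorphism in (2.2) is $\{I,\epsilon\epsilon^\dagger\}=I$ on $S\otimes_{\mathbb H}R$. On $\mathfrak g\otimes S$ it is $-\{I,2\Pi+\Pi'\}$. Here $\Pi$ projects onto the span of $\gamma_1\epsilon,\gamma_2\epsilon,\gamma_3\epsilon$, and $\Pi'$ onto the span of $\epsilon,I\epsilon$. Since $\Pi+I\Pi I^{-1}+\Pi'=1$, this equals $-2I$.

It remains to compute $\langle\beta,\Gamma_{I\epsilon}\nabla f\rangle$. Let $(m_i)=(-2,-2,-2,1,1)$. For $i<j<k$, the coefficient of $\langle[x_i,x_j],x_k\rangle$ is
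$$-(m_i+m_j+m_k)\langle\epsilon,\gamma_i\gamma_j\gamma_kI\epsilon\rangle .$$
It is $-6$ for $(1,2,3)$. Otherwise it vanishes, because either the sum of the $m$'s is zero or the matrix is skew. The terms containing $q$ are $\sum_k(\frac12m_k+1)\langle\mathbf u_kx_kq,q\rangle$, where $\mathbf u_k=\operatorname{Im}(\epsilon^\dagger\gamma_kI\epsilon)$. They vanish because $\mathbf u_4=\mathbf u_5=0$. ∎

The last term of (3.1) equals $-2J+\mathrm i\hat I$, so it is bounded in each degree. Since $D_t$ is linear in $\epsilon$, it maps degree $m$ into degrees $m\pm\frac12$. Lemma 2.2 gives
$$\operatorname{Av}\{D_t,c(\Xi z)\}=\begin{cases}2\mathrm i\mathcal L_{\Omega_{12}},&\Omega=\Omega_{12},\\ -2J+2|x_4|^2+2|x_5|^2-|q|^2,&\Omega=\Omega_{45}.\end{cases} \tag{3.2}$$

The following lemma controls the cubic term in (3.1).

**Lemma 3.3.** *There is a smooth equivariant map $\zeta:\mathfrak g^3\setminus0\to\mathfrak g^3$, homogeneous of degree one, such that*
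$$\langle\zeta(x),x\rangle\ge\tfrac12|x|^2,\qquad |\langle[x_i,x_j],\zeta_k(x)\rangle|\le C|x|^{-1}\sum_{l<m}|[x_l,x_m]|^2 .$$

*Proof.* The conditions are convex, so it suffices to construct $\zeta$ near each orbit in the unit sphere. Near a noncommuting triple take $\zeta=x$.

Let $a$ be a commuting triple, with centralizer $\mathfrak l$ and $\mathfrak m=\mathfrak l^\perp$. By the slice theorem, nearby points are conjugate to $b+w$, where $b\in\mathfrak l^3$, $w\in\mathfrak m^3$ and $\sum[a_i,w_i]=0$. For such $w$,
$$\sum_{i<j}|[a_i,w_j]-[a_j,w_i]|^2=\sum_{i,j}|[a_i,w_j]|^2\ge C^{-1}|w|^2 .$$
Hence $\sum|[x_i,x_j]|^2\ge C^{-1}|w|^2$ near $a$. Let $\zeta(b+w)$ be the projection of $b$ onto the centre of $\mathfrak l$, extended equivariantly. Then $\zeta(a)=a$, and $\langle[x_i,x_j],\zeta_k\rangle=\langle[w_i,w_j],\zeta_k\rangle=O(|w|^2)$. ∎

**Theorem 3.4.** *Fix $t_0>0$ and a finite set of degrees. In these degrees the following hold uniformly for $t\ge t_0$.*

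1. $\||z|\Psi\|+\|Q_t\Psi\|\le C(\|D_t\Psi\|+\|\Psi\|)$.
2. *The spectrum of $D_t^2$ is discrete and lies in $\{0\}\cup[C^{-1},\infty)$. The kernel is even.*

*Moreover, the dimension of the kernel in each degree is independent of $t>0$.*

*Proof.* (1) Fix $\delta>0$ and cut off $\zeta$ inside a large ball. Then $|\langle[x_i,x_j],\zeta_k\rangle|\le\delta|\beta|^2$. The vector field $Y=(-2\zeta,x_4,x_5,q)$ has bounded derivative, and $\langle\nabla f,Y\rangle\ge|z|^2-C$. By (2.2),
$$\operatorname{Av}\{D_t,c(\Gamma_{I\epsilon}Y)\}=2\langle\nabla f,Y\rangle-4t\sum_{\rm cyc}\langle[x_1,x_2],\zeta_3\rangle-2\mathrm i\,\partial_{\Omega_{45}x}+O(1).$$
Therefore, for compactly supported $\Psi$,
$$2\||z|\Psi\|^2\le C_\delta\big(\|D_t\Psi\|\,\||z|\Psi\|+\|\Psi\|^2\big)+12\,\delta t\,\||\beta|\Psi\|^2 .$$
Estimate the last term using (2.5) and $\|Q_t\Psi\|\le\|D_t\Psi\|+2\||z|\Psi\|$. For $\delta$ small compared with $t_0$ we obtain (1), which extends to the whole domain by density.

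(2) Discreteness follows from (1) and ellipticity. An odd eigenfunction may be taken to have a definite weight for $\Omega_{12}$, of absolute value at least $\frac12$. Then (3.2) gives $\|\Psi\|^2\le C\|D_t\Psi\|\,\||z|\Psi\|$. By (1), its eigenvalue is bounded below. Applying $D_t$ transfers this bound to the nonzero even eigenvalues.

After a dilation, $D_t$ becomes $t^{1/3}(Q_1+t^{-2/3}c(\Gamma_{I\epsilon}\nabla f))$. By (1) and the min–max principle, the eigenvalues of $D_t^2$ in each degree are continuous in $t$. The last assertion now follows from (2). ∎

## 4. Several intermediate results

We let $t\to\infty$ through the integers and take limits along a fixed free ultrafilter. This only avoids repeated passage to subsequences. Let $\mathbf H$ be the Hilbert space of bounded sequences $\Psi=(\Psi_t)$ in $\mathcal H$, modulo null sequences, with norm $\lim\|\Psi_t\|$.

Call a sequence *admissible* if it lies in finitely many degrees and $D\Psi=(D_t\Psi_t)$ is bounded. For such a sequence, Theorem 3.4 and (2.5) show that the measure
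$$\nu_\Psi=\lim|\Psi_t|^2\,dz$$
has mass $\|\Psi\|^2$ and is supported in $\beta^{-1}(0)$.

Let $\mathcal Z^m\subset\mathbf H$ consist of the sequences of degree $m$ with $\Psi_t\in\ker D_t$. It has the same finite dimension as each of these kernels. Put $\mathcal Z=\bigoplus\mathcal Z^m$, with character $\operatorname{ch}\mathcal Z=\sum_m(\dim\mathcal Z^m)\,u^{-m}$. Applying Theorem 3.4(1) to $|z|\Psi_t$ shows that $\||z|^2\Psi_t\|$ is bounded for $\Psi\in\mathcal Z$. So the second moments of $|\Psi_t|^2dz$ converge to those of $\nu_\Psi$.

We write $\mathcal Z_d$ for the space $\mathcal Z$ of the quiver theory $(G,R)$, with its free fields included. The three theorems below are proved in Sections 6, 7 and 8.

**Theorem 4.1.** *We have $\operatorname{ch}\mathcal Z_d=h_d(u)$. If a vertex is frozen, then $\operatorname{ch}\mathcal Z_d=(u-1)h_d(u)$.*

Let $y$ be the component of $x$ orthogonal to the scalars, or $y=x$ if a vertex is frozen. The states forming a single cluster make up the graded subspace
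$$\mathcal P_d=\{\Psi\in\mathcal Z_d:\lim\||y|\Psi_t\|=0\}.$$
For a decomposition $\mathbf d$ of $d$ into nonzero parts $d^1+\dots+d^p$, let $\mathfrak S_{\mathbf d}$ be the group permuting equal parts. A frozen vertex lies in exactly one part and remains frozen there.

**Theorem 4.2.** *There is an isomorphism of graded spaces*
$$\mathcal Z_d\cong\bigoplus_{\mathbf d}\big(\mathcal P_{d^1}\otimes\dots\otimes\mathcal P_{d^p}\big)^{\mathfrak S_{\mathbf d}},$$
*where the sum is over the unordered decompositions of $d$.*

**Theorem 4.3.** *For any pair $(G,R)$, let $\mathcal B=\{\Psi\in\mathcal Z:\lim\||x|\Psi_t\|=0\}$. Its degree zero part $\mathcal B^0$ is isomorphic to $\mathcal K$. In particular, $\mathcal K$ is finite dimensional.*

## 5. Proof of main theorem

*Proof of Theorem 1.2.* Suppose first that no vertex is frozen. Theorems 4.1 and 4.2 give
$$\sum_dh_d\,\tau^d=\operatorname{Exp}\Big(\sum_{d\neq0}\operatorname{ch}\mathcal P_d\ \tau^d\Big).$$
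Comparing with (2.6), we find $\operatorname{ch}\mathcal P_d=A_d/(u-1)$.

The theory is the product of $(U(1),0)$, $g$ copies of $(\{1\},\mathbb H)$, and $(G^\circ,R^\circ)$. For a product, $D_t^2$ is the sum of the Witten Laplacians of the factors, so its kernel is the tensor product of their kernels. By Theorem 4.1, the two kinds of free factor have characters $1/(u-1)$ and $u$. Therefore
$$\operatorname{ch}\mathcal B(G^\circ,R^\circ)=u^{-g}A_d(u). \tag{5.1}$$

Freezing a vertex multiplies $\operatorname{ch}\mathcal Z_d$ by $u-1$. Each summand in Theorem 4.2 has exactly one frozen factor, and $\mathfrak S_{\mathbf d}$ fixes it. By induction on $d$, freezing also multiplies $\operatorname{ch}\mathcal P_d$ by $u-1$. The factor $(U(1),0)$ is now absent, so (5.1) holds again.

In both cases Theorem 4.3 completes the proof. ∎

*Proof of Corollary 1.3.* For a quiver without loops, $A_d(0)$ is the root multiplicity of $d$. This is Kac's conjecture, proved by Hausel [Ha]. ∎

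*Proof of Corollary 1.4.* Take one vertex with a loop, joined to a frozen vertex by $N$ arrows. Let $d=(k,1)$, so that $g=1$. Compare the terms of order one and zero in the second variable of (2.6). With $\ell(\lambda)$ the number of parts of $\lambda$, we get
$$\sum_{k\ge0}A_{(k,1)}(u)\,\tau^k=\frac{\sum_\lambda u^{N\ell(\lambda)}\tau^{|\lambda|}/b_\lambda}{\sum_\lambda\tau^{|\lambda|}/b_\lambda}=\prod_{m\ge1}\prod_{i=1}^N\frac1{1-u^i\tau^m}.$$
The last step uses Euler's identity
$$\sum_\lambda v^{\ell(\lambda)}\tau^{|\lambda|}/b_\lambda=\prod_{m\ge1,\,j\ge0}(1-vu^{-j}\tau^m)^{-1}.$$
The coefficient of $u\tau^k$ is $1$ for every $k\ge1$. ∎

## 6. Small coupling: Proof of Theorem 4.1

By Theorem 3.4, we may compute the kernel as $t\to0$. Substituting $z/t$ for $z$ turns (3.1) into
$$-t^2\Delta+t^{-2}\mathcal U+2\mathrm i\,(\mathcal M(z)+I_0)^\wedge-2\mathrm i\,\partial_{\Omega_{45}x},$$
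where
$$\mathcal U=\sum_{\rm cyc}|[x_1,x_2]-2x_3|^2+|x_4|^2+|x_5|^2+|q|^2+\sum_{i<j,\ j\ge4}|[x_i,x_j]|^2+\sum_i|x_iq|^2+|\mu|^2 .$$

This potential grows at least quadratically. Indeed, let $x\in\mathfrak g^3$, and let $\theta$ be the vector with components $[x_2,x_3]-2x_1$ and cyclic permutations. If $|\theta|\le|x|$, Lemma 3.3 gives $\langle\theta,\zeta\rangle\le-|x|^2+C|x|$. So $|\theta|\ge C^{-1}|x|$ for large $x$.

The zeros of $\mathcal U$ are the homomorphisms $\mathfrak{su}(2)\to\mathfrak g$. Their orbits are indexed by tuples of partitions $\lambda=(\lambda^v)$. The stabilizer is $G_\lambda=\prod_{v,k}U(m_k(\lambda^v))$, where $v$ runs over the unfrozen vertices.

We compute the quadratic model at such a point; for the adjoint case compare [DSV]. Write $\mathbf L\cdot\mathbf S$ for the usual coupling of this $\mathfrak{su}(2)$ to the spin of $\mathrm{Spin}(3)$.

* The linearization of $\theta$ is $-2(\mathbf L\cdot\mathbf S+1)$, with spin $1$. Its kernel is the tangent space of the orbit.
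* On $x_4,x_5,q$, the squared frequency is $1-x_1^2-x_2^2-x_3^2$.
* We have $\mathcal M+I_0=I\Sigma$, where $\Sigma=-4\mathbf L\cdot\mathbf S-2$ on $\mathfrak g\otimes S$ and $\Sigma=4\mathbf L\cdot\mathbf S+1$ on $S\otimes_{\mathbb H}R$, with spin $\frac12$.

The Clebsch–Gordan rule gives the following contributions from one irreducible summand of spin $l$. Multiplicities are in brackets.

| summand of | normal frequencies | eigenvalues of $\Sigma$ |
|---|---|---|
| $\mathfrak g\otimes_{\mathbb R}\mathbb C$ | $2l+2\ [2l+3]$, $\ 2l\ [(2l-1)_+]$, $\ 2l+1\ [4l+2]$ | $-(2l+2)\ [8l+8]$, $\ 2l\ [8l]$ |
| $R\otimes_{\mathbb R}\mathbb C$ | $2l+1\ [2l+1]$ | $2l+1\ [2l+2]$, $\ -(2l+1)\ [2l]$ |

In each row the frequencies add up to $\frac12\operatorname{tr}|\Sigma|$. The common values are $16l^2+16l+8$ and $(2l+1)^2$. So the Gaussian times the vacuum of $I\Sigma$ has energy zero.

By (2.1), the degree of this state is $-\frac18\operatorname{tr}\operatorname{sgn}\Sigma$. The two rows contribute $1$ and $-\frac14$ respectively. Since $R\otimes_{\mathbb R}\mathbb C\cong(E\oplus E^*)^{2}$, the degree is
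$$e(\lambda)=\sum_{v\text{ unfrozen}}\langle\lambda^v,\lambda^v\rangle-\sum_{v\to v'}\langle\lambda^v,\lambda^{v'}\rangle .$$
The connected group $G_\lambda$ fixes this state. This follows from (2.1), because $\gamma_4$ commutes with $G_\lambda$ and anticommutes with $I\Sigma$.

A quantum of $(x_4,x_5)$ with spin $l$ and degree $\pm1$ has energy $2(2l+1)\mp2$. All other excitations have positive energy. Hence the kernel of the model is the symmetric algebra on $\mathfrak g_\lambda\otimes\mathbb C$, with generators of degree one. By Chevalley's theorem, its $G_\lambda$-invariant part has character $u^{-e(\lambda)}/\prod_{v\text{ unfrozen}}b_{\lambda^v}$.

In a fixed degree, our operator is a semiclassical Schrödinger operator with a lower order matrix potential of linear growth. We apply the harmonic approximation [Si]: for each $k$, its $k$-th eigenvalue converges to the $k$-th eigenvalue of the direct sum of the models.

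The usual proof applies to equivariant functions as follows. Localize at distance $t^{4/5}$ from the orbits. Outside, the total potential is at least $C^{-1}t^{-2/5}$. Inside, equivariant functions are $G_\lambda$-equivariant functions of the normal variable $w$, in which the minimum is nondegenerate. Derivatives along the orbit contribute only $t^2\,O(|\Psi|^2+|w|^2|\nabla_w\Psi|^2)$ to the quadratic form.

The models have no odd kernel. So for small $t$ there are no small eigenvalues in degrees $m\pm\frac12$ when $m\in\mathbb Z$. Applying $D_t$ shows that the small eigenvalues in degree $m$ are exactly zero. Summing over $\lambda$ gives $h_d$. In the frozen case the factor $1/(u\,b_{(1)})=1/(u-1)$ is absent. ∎

## 7. Adiabatic limit: Proof of Theorem 4.2

### 7.1. The normal bundle of a cluster decomposition

Fix $\mathbf d$ with $p\ge2$ parts, and split each $\mathbb C^{d_v}$ accordingly. Let $Z\subset G$ be the torus of block scalars. Its normalizer is $L=(\prod_rG_{d^r})\rtimes\mathfrak S_{\mathbf d}$. Separate block diagonal and off-diagonal parts:
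$$\mathfrak g=\mathfrak l\oplus\mathfrak m,\quad R=R'\oplus R'',\quad V=V'\oplus V'',\quad W=W'\oplus W''.$$
Objects of the theory $(L,R')$ carry a prime.

Write $b\in V'$ as $(a+y,q)$, where $a$ is block scalar and $y$ is orthogonal to the block scalars. Thus $a$ consists of positions $a^1,\dots,a^p\in\mathbb R^5$, with position $0$ for a frozen block. Put
$$\varrho=\min_{r\ne s}|a^r-a^s|,\qquad X=X_{\mathbf d}=\{b\in V':\ y=0,\ \mu(q)=0,\ \varrho>0\}.$$
For $p=1$ put $X=\{y=0,\ \mu(q)=0\}$. Simultaneous diagonalization of the $x_i$ shows that $\beta^{-1}(0)$ is the disjoint union of the sets $GX_{\mathbf d}$.

For $b$ near $X$ define
$$T:\mathfrak m\to V'',\quad T\xi=\xi b;\qquad B=d\beta_b:V''\to W'';\qquad N_b=(T\mathfrak m)^\perp\subset V''.$$
Equivariance gives $BT\xi=\xi\beta(b)$.

**Lemma 7.1.** *If $y=0$ and $\varrho>0$, then $\mathcal M(b)$ is invertible on $W''$. For $b\in X$, the operator $\Lambda=(B^*B+TT^*)^{1/2}$ is positive. It equals $|T|$ on each copy of $\mathfrak m$ and an $\mathbb H$-linear operator $\Lambda_0$ on $R''$. Moreover,*
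$$|\mathcal M(b)|=(|T|\otimes1)\oplus(1\otimes\Lambda_0)\quad\text{on }W''.$$

*Proof.* The operator $\mathcal M(a,0)$ equals $\sum\gamma_ia_i$ on the first summand of $W''$ and its negative on the second. The operator $\mathcal M(0,q)$ is off-diagonal and commutes with all $\gamma_i$ and $a_i$. So the two anticommute, and
$$|\mathcal M(b)|^2=-\sum a_i^2+|\mathcal M(0,q)|^2>0 .$$

Now let $b\in X$ and $T_q\xi=\xi q$. For $w=(w_1,\dots,w_5,w_0)\in V''$ we have $T^*w=\sum[a_i,w_i]+T_q^*w_0$. Also $|Bw|^2$ is the quadratic part of $|\beta(b+w)|^2$. The terms mixing different components cancel in the sum, leaving
$$|Bw|^2+|T^*w|^2=\sum_{j=1}^5|Tw_j|^2+\sum_i|a_iw_0|^2+\sum_{A=0}^3|T_q^*\mathbf j_Aw_0|^2 .$$
This proves the claims about $\Lambda$.

Since $\mu(q)=0$, we have $T_q^*\mathbf j_AT_q=0$ for $A\ge1$. By (2.3), $|\mathcal M(0,q)|^2$ is therefore $T_q^*T_q\otimes1$ on the first summand and $1\otimes\sum_{A=0}^3\mathbf j_AT_qT_q^*\bar{\mathbf j}_A$ on the second. This gives the last formula. ∎

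The map $G\times_LN\to V$, $[h,b,w]\mapsto h(b+w)$, is a local diffeomorphism along $G\times_LX$, and it embeds that set. Hence it is an open embedding near the zero section over some neighbourhood $U$ of $X$ in $V'$. We call the image the *tube*.

All neighbourhoods and cutoff functions are taken invariant under the gauge group and $\mathrm{Spin}(5)$. Estimates are locally uniform in $U$. After shrinking $U$ and the tube, we may assume the following.

* $\mathcal M(b)$ is invertible on $W''$, and $B$ is injective on $N_b$.
* $|\beta(b+w)|\ge C^{-1}|w|$, because the $W''$-component of $\beta(b+w)$ is $Bw+O(|w|^2)$.
* Apart from $GX$, the tube meets only strata with more than $p$ parts.

### 7.2. The fibrewise ground state

**Lemma 7.2.** *There is a smooth unit vector $\psi_b$ in the vacuum of $\mathcal M(b)|_{W''}$ which is even, is equivariant under $L\times\mathrm{Spin}(5)$, and satisfies $\langle\psi,d\psi\rangle=0$ wherever $y=0$.*

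*Proof.* First let $y=0$. The vacuum is the tensor product of the vacua on the summands $W_{rs}$ joining two blocks. Each factor depends only on $q\in R'$ and $\alpha=a^r-a^s\neq0$.

At $q=0$ the line depends only on $\alpha/|\alpha|$. The stabilizer $\mathrm{Spin}(4)$ of $\alpha$ is semisimple, so it acts trivially on this line. Thus the line is even and has a $\mathrm{Spin}(5)$-equivariant unit section over the sphere, unique up to a constant. Extend the section by parallel transport along rays in $R'$.

We claim that this section is parallel. Its connection form vanishes on $\alpha^\perp$ by $\mathrm{Spin}(4)$-invariance. For the other directions we may take $\alpha\in\mathbb R_+e_1$. The orthogonal map $\Theta=\gamma_2\oplus(-\gamma_2)$ of $W_{rs}$ anticommutes with $\mathcal M(b)$ for all such $\alpha$ and all $q$. An antiunitary map conjugating $c(e)$ to $c(\Theta e)$ therefore preserves all these vacuum lines. It reverses the sign of the curvature, so the curvature vanishes on $\mathbb R_+e_1\times R'$. This proves the claim.

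The group $L$ acts on the product of these sections by a character, which we compute at $q=0$. It is trivial on the identity component by (2.1), since for $\alpha=e_1$ the map $\gamma_2$ commutes with $\mathfrak l$ and anticommutes with $\mathcal M|_{W_{rs}}$.

Let $h$ be the transposition of two equal parts $r,s$. The factors other than $W_{rs}$ are fixed or exchanged in pairs. They are even, so they contribute $1$. On $W_{rs}$, with $\alpha=e_1$, we have $\mathcal M=\pm\mathsf J\gamma_1$. Here $\mathsf J$ is the complex structure generated by the $r$-th circle of $Z$. The involution $h$ anticommutes with $\mathsf J$. Hence each eigenspace of $I\mathcal M$ is a graph over the fixed space $W^+$ of $h$ in $W_{rs}$.

The element $\gamma_1\gamma_2\in\mathrm{Spin}(3)$ reverses $e_1$, so $h\gamma_1\gamma_2$ preserves these graphs. It acts on the vacuum by $\det_{\mathbb C}(\gamma_1\gamma_2|_{W^+})=1$. So the character is trivial.

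For small $y$, let $\psi_b$ be the normalized projection of $\psi_{(a,q)}$ onto the vacuum at $b$. This preserves equivariance, and the connection form vanishes in the $y$-directions at $y=0$. ∎

On $L^2(N_b,\mathcal F'')$ consider the operators
$$F=-\mathrm i\sum_\nu c(\Gamma e_\nu)\partial_{w_\nu}+c(Bw),\qquad H''=-\Delta_w+|Bw|^2+2\mathrm i\widehat{\mathcal M(b)} .$$
The ground state of $H''$ is $\omega_b=\varphi_b(w)\psi_b$, where $\varphi_b$ is a positive normalized Gaussian. Denote its energy by $\mathcal E(b)$. For $b\in X$, Lemma 7.1 gives
$$\mathcal E(b)=(\operatorname{tr}\Lambda-\operatorname{tr}|T|)-\tfrac12\operatorname{tr}|\mathcal M(b)|=0 .$$

**Lemma 7.3.** *After shrinking $U$, the operator $F$ on $Z$-invariant vectors has a one-dimensional kernel and a locally uniform spectral gap. Moreover, $\|F\omega_b\|\le C|\beta(b)|$.*

*Proof.* Let $P$ be the projection onto $N_b$, and let $\nabla$ be the connection on $N$ induced by $P$. Differentiating the first identity of (2.4) gives $P\Gamma^*B=-P\phi$, where $\phi=\phi(b)$. Also $BP=B+O(|\beta(b)|)$. By (2.2) and (2.4),
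$$F^2=H''-2\mathrm i(\hat\phi-\partial_{P\phi w})+O(|\beta(b)|), \tag{7.1}$$
where the error is an endomorphism of $\mathcal F''$.

For $b\in X$, the element $\phi$ lies in the Lie algebra of $Z$. Hence $F^2=H''$ on $Z$-invariant vectors, and the graph norm of $F$ controls $w$ and $\partial_w$. Trivialize $N$ locally and $Z$-equivariantly. Changing $b$ perturbs $F$ by an operator that is linear in $w,\partial_w$ and has small coefficients. By the Kato–Rellich theorem and perturbation theory, $F$ retains exactly one simple eigenvalue near zero. Since $F$ is odd, this eigenvalue is zero.

Equivariance gives $(\hat\phi-\partial_{P\phi w})\omega=\nabla_{\phi b}\omega$, and (2.4) gives $|\phi b|\le|\beta(b)|$. So (7.1) yields $(F^2-\mathcal E)\omega=O(|\beta(b)|)$. Near $X$, the energy $\mathcal E$ is less than half the gap of $F^2$. The estimate follows from the spectral theorem. ∎

### 7.3. The operator on the base

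Restrict an equivariant function on the tube to $N$, multiply it by the square root of the volume density, and dilate the fibres unitarily so that $z=b+t^{-1/2}w$. This identifies it isometrically with an $L$-equivariant function of $(b,w)$. For each $b$, this function is $Z$-invariant.

Fix a cutoff in the tube that equals one near the zero section. For $\eta\in\mathcal H'$ with compact support in $U$, let $\mathcal I_t\eta$ be this cutoff times $\eta(b)\otimes\omega_b(w)$. The cutoff produces exponentially small errors, which we omit. Thus $\mathcal I=(\mathcal I_t)$ is isometric in the limit and preserves degrees.

**Proposition 7.4.** *Let $\Psi$ and $\eta$ be admissible for $G$ and $L$ respectively, with all $\eta_t$ supported in one compact subset of $U$.*

1. *For invariant $\chi\in C_c(U)$, regarded also as a function on the tube, $\|\chi\,\mathcal I^*\Psi\|^2=\int|\chi|^2d\nu_\Psi$.*
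2. *Suppose that $\nu_\eta$ is carried by $X$, or that $\nu_\Psi$ is carried by $GX$ within the tube. Then*
$$\langle D\Psi,\mathcal I\eta\rangle=\langle\Psi,\mathcal ID'\eta\rangle .$$

*Proof.* After multiplying by a cutoff, we may assume that $\Psi$ is supported in a compact subset of the tube. By (2.5) and $|\beta(b+w)|\ge C^{-1}|w|$, in the dilated coordinates we have
$$\|w\Psi_t\|+\|\partial_w\Psi_t\|+t^{-1/2}\|\nabla_b\Psi_t\|+t^{1/2}\||\beta(b)|\Psi_t\|\le C. \tag{7.2}$$
The last two bounds also hold for $\eta_t$.

*Step 1: expansion of the operator.* We have $\beta(b+w)=\beta(b)+Bw+\beta(w)$. Every vector at $b+w$ is uniquely the sum of an orbit vector $\xi(b+w)$, with $\xi\in\mathfrak m$, and a tangent vector to $N$. On equivariant functions, the derivative along the orbit vector is $\hat\xi$. Taylor expansion in $w$ gives
$$Q_t=t^{1/2}F+Q'_t+\mathcal R_0+t^{-1/2}\mathcal R_1\nabla_b+\mathcal R_2 . \tag{7.3}$$
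Here $Q'_t$ is formed with the connection $\nabla$, and $\mathcal R_1$ is a matrix linear in $w$. The remainder has the form
$$\mathcal R_2=O(1+|w|^2)\,\big(t^{-1}\nabla_b+t^{-1/2}\partial_w+t^{-1/2}\big).$$
The term of order one is
$$\mathcal R_0=c(\beta(w))-\mathrm i\sum_\nu c(\Gamma e_\nu)\,Y_\nu-\mathrm i\sum_k c(\Gamma\xi_kb)\,\widehat{\xi_k} . \tag{7.4}$$
In this formula $(e_\nu)$ and $(\xi_kb)$ are orthonormal bases of $V$ and $T\mathfrak m$. Each $Y_\nu$ is a real linear vector field on $N_b$ plus a real constant coming from the density.

*Step 2: concentration in the Gaussian.* Cut off $\Psi_t$ at $|w|\sim M$ and call the result $\Phi_t$. By (7.2) and (7.3), $\|\Psi_t-\Phi_t\|\le C/M$ and
$$\|(F+t^{-1/2}Q'_t)\Phi_t\|\le C/M+o(1).$$
The Clifford variables of $F$ and $Q'_t$ anticommute. So $\{F,Q'_t\}$ involves only $\nabla_bF$, which is independent of $t$ and linear in $w,\partial_w$. Squaring gives $\|F\Phi_t\|\le C/M+o(1)$.

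Apply Lemma 7.3 and let $M\to\infty$. With $v_t=\mathcal I_t^*\Psi_t$, we obtain $\Psi_t-\mathcal I_tv_t\to0$. This proves (1).

*Step 3: compression.* By Lemma 7.3, $t^{1/2}F\omega=O(t^{1/2}|\beta(b)|)$. The Gaussian absorbs all powers of $w$ and $\partial_w$. Hence (7.2) and (7.3) show that $Q_t\mathcal I_t\eta_t$ is bounded. Pairing (7.3) fibrewise with $\omega$ shows in the same way that $Q'_tv_t$ is bounded.

The fibrewise expectation of $F$ in $\omega$ vanishes because $F$ is odd. That of $\mathcal R_1$ vanishes because $\varphi_b$ is an even function. By Step 2,
$$\langle Q_t\Psi_t,\mathcal I_t\eta_t\rangle=\langle v_t,(Q'_t+\mathcal V)\eta_t\rangle+o(1). \tag{7.5}$$
Here the smooth matrix function $\mathcal V(b)$ is the sum of $\langle\omega,\mathcal R_0\omega\rangle$ and the connection term involving $\langle\omega,\nabla\omega\rangle$.

*Step 4: the potential on $X$.* Terms odd in the Clifford variables of $W''$ have zero expectation. So (7.4) gives $\mathcal V=c(\vartheta)$ with $\vartheta\in W'\otimes_{\mathbb R}\mathbb C$. Since (7.3) is symmetric for every $t$, the matrix $\mathcal V$ is self-adjoint and $\vartheta$ is real. It therefore suffices to find the real part of each contribution to $\vartheta$. Let $b\in X$.

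The connection term vanishes by Lemma 7.2. The terms $Y_\nu$ contribute purely imaginary vectors.

Choose the $\xi_k$ to be eigenvectors of $|T|$, with eigenvalues $\lambda_k$. The component along $e\in W'$ of the contribution of the last term in (7.4) is
$$-\tfrac{\mathrm i}2\sum_k\langle c(\Gamma\xi_kb)\,c(\xi_ke)\rangle .$$
By (2.3) and Lemma 7.1, $(\operatorname{sgn}\mathcal M)\Gamma\xi_kb=\lambda_k\,\xi_k\otimes\epsilon$. This is orthogonal to $\xi_ke$, because $[\xi_k,\xi_k]=0$. By (2.1), this contribution is also purely imaginary.

There remains the Gaussian mean of $\beta(w)$, with covariance $\frac12\Lambda^{-1}$ on $N_b$. If we take this covariance on all of $V''$ instead, the mean is zero. Indeed, by Lemma 7.1, different components of $w$ are then uncorrelated, and $\operatorname{tr}(\mathbf j_A\xi\Lambda_0^{-1})=0$ by $\mathbb H$-linearity. Therefore
$$\vartheta=-\tfrac12\sum_k\lambda_k^{-1}\beta(\xi_kb).$$
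Differentiating $\beta(e^{s\xi}b)=0$ twice gives $\beta(\xi b)=-\frac12d\beta_b(\xi^2b)$. So on $X$,
$$\mathcal V=c(d\beta_b\,\kappa),\qquad \kappa=\tfrac14\sum_k\lambda_k^{-1}\xi_k^2b .$$
The same formula defines a smooth equivariant vector field $\kappa$ on $U$, since it is a contraction with $|T|^{-3}$.

*Step 5: the potential disappears.* The function $\mathcal V-c(d\beta\,\kappa)$ is continuous and vanishes on $X$. By the hypothesis in (2), it contributes $o(1)$ to (7.5). Furthermore,
$$c(d\beta\,\kappa)=t^{-1}[\partial_\kappa,Q'_t]+t^{-1}O(1)\nabla_b .$$
Both $Q'_tv_t$ and $Q'_t\eta_t$ are bounded, and the gradients of $v_t$ and $\eta_t$ are $O(t^{1/2})$. So this term contributes $O(t^{-1/2})$.

Finally, the deformation term $c(\Gamma_{I\epsilon}\nabla f)$ commutes with $\mathcal I_t$ up to $O(t^{-1/2})$. This proves (2). ∎

### 7.4. End of the proof

We need two estimates. First, suppose that $\Phi\in\mathbf H$ has degree $m$, and that
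$$|\langle\Phi,D\zeta\rangle|\le\delta\,(\|\zeta\|+\|D\zeta\|)$$
for all admissible $\zeta$ of degrees $m\pm\frac12$. Then
$$\operatorname{dist}(\Phi,\mathcal Z^m)\le C\delta. \tag{7.6}$$
To see this, apply $D_t^{-1}$ to the component of $\Phi_t$ orthogonal to the kernel. By Theorem 3.4(2) the result is admissible, and we take it as $\zeta_t$.

Second, $(Q'_t)^2$ is $-\Delta_a$ plus a nonnegative operator. Hardy's inequality in $\mathbb R^5$ and Theorem 3.4(1) give, in any finite set of degrees,
$$\|(1+\varrho^{-1})\zeta\|\le C(\|\zeta\|+\|D'\zeta\|). \tag{7.7}$$

Choose $\chi_\delta\in C_c^\infty(U)$ with $0\le\chi_\delta\le1$ such that, on $X$,
$$\chi_\delta\to1\ \text{ pointwise as }\delta\to0,\qquad |\nabla\chi_\delta|\le C\delta(1+\varrho^{-1}).$$
Such a function is a product of cutoffs in $\delta|b|$ and in each $\delta\log|a^r-a^s|$, and a function equal to one near the resulting compact subset of $X$.

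Let $\mathcal P_{\mathbf d}$ be the summand in Theorem 4.2. All the kernels are even, so
$$\mathcal Z'=\Big(\bigotimes_r\mathcal Z_{d^r}\Big)^{\mathfrak S_{\mathbf d}},$$
with the ordinary permutation action. By Theorem 4.1, each degree of the tensor product is a finite sum. The form $\lim\||y|\eta_t\|^2$ is a sum of nonnegative forms on the factors. Hence $\mathcal P_{\mathbf d}$ consists of the $\eta\in\mathcal Z'$ for which $\nu_\eta$ is carried by $\{y=0\}$. By (7.7), such a measure is carried by $X$.

*From clusters to zero modes.* Let $\eta\in\mathcal P_{\mathbf d}$ have degree $m$. For admissible $\zeta$, Proposition 7.4(2) and (7.7) give
$$|\langle D\zeta,\mathcal I\chi_\delta\eta\rangle|=|\langle\zeta,\mathcal I[D',\chi_\delta]\eta\rangle|\le C\delta\|\zeta\|\|\eta\| .$$
The limit $\iota\eta=\lim_{\delta\to0}\mathcal I\chi_\delta\eta$ exists by dominated convergence. By (7.6) it lies in $\mathcal Z_d^m$. The map $\iota$ is isometric, and $\nu_{\iota\eta}$ is carried by $GX_{\mathbf d}$. For $p=1$, let $\iota$ be the inclusion of $\mathcal P_d$. The images for different $\mathbf d$ have mutually singular measures, so they are orthogonal.

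*Completeness.* Suppose that $0\ne\Psi\in\mathcal Z_d^m$ is orthogonal to all these images. Among the $\mathbf d$ with $\nu_\Psi(GX_{\mathbf d})>0$, choose one with the largest number $p$ of parts. If $p=1$, then $\Psi\in\mathcal P_d$, a contradiction.

Otherwise $\nu_\Psi$ is carried by $GX$ within the tube. By Proposition 7.4(1), the limit $\eta=\lim_{\delta\to0}\chi_\delta\mathcal I^*\Psi$ exists, and $\|\eta\|^2=\nu_\Psi(GX)>0$. For $\zeta$ admissible for $L$,
$$\langle\chi_\delta\mathcal I^*\Psi,D'\zeta\rangle=\langle\Psi,\mathcal ID'\chi_\delta\zeta\rangle-\langle\mathcal I^*\Psi,[D',\chi_\delta]\zeta\rangle .$$
The first term vanishes by Proposition 7.4(2). By Proposition 7.4(1), the second is at most $C\delta\|\Psi\|\,\|(1+\varrho^{-1})\zeta\|$.

Now (7.7) and (7.6) show that $\eta\in\mathcal Z'$. Its measure is carried by $X$, so $\eta\in\mathcal P_{\mathbf d}$. But then $\langle\Psi,\iota\eta\rangle=\|\eta\|^2>0$, a contradiction. ∎

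## 8. A Hardy inequality: Proof of Theorem 4.3

The case $V=0$ is trivial. Otherwise $\dim V\ge4$, so the smooth functions with compact support in $V\setminus0$ form a core for $Q_t$.

**Proposition 8.1.** *There is a constant $C$, independent of $t$, such that*
$$\||z|^{-1}\eta\|\le C\|Q_t\eta\|\qquad\text{for odd }\eta\in\operatorname{Dom}Q_t, \tag{8.1}$$
$$\operatorname{dist}(\Phi,\ker Q_t)\le C\||z|Q_t\Phi\|\qquad\text{for even }\Phi\in\operatorname{Dom}Q_t. \tag{8.2}$$

*Proof.* The squares of both sides of (8.1) are $\mathrm{Spin}(5)$-invariant forms. By Schur's lemma, it suffices to treat a highest weight vector $\eta$ in the core. Its weight $\lambda$ for $\Omega=\Omega_{12}+\Omega_{45}$ is a positive integer, because $\eta$ is odd. The value $\lambda=1$ occurs only for the spin representation $\mathbb C^4$.

For this $\Omega$ we have $|\Xi z|\le|z|$ and
$$\operatorname{Av}|\Xi z|^2=|z|^2-|x_3|^2-\tfrac12|q|^2 .$$
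Lemma 2.2 gives
$$\operatorname{Av}\{Q_t,|z|^{-2}c(\Xi z)\}=2\mathrm i|z|^{-2}\mathcal L_\Omega+\operatorname{Av}\,[Q_t,|z|^{-2}]\,c(\Xi z).$$
The last term has pointwise norm at most
$$2|z|^{-3}\operatorname{Av}|\Xi z|\le|z|^{-4}\big(|z|^2+\operatorname{Av}|\Xi z|^2\big).$$
Pairing with $\eta$, we obtain
$$\int\frac{2(\lambda-1)|z|^2+|x_3|^2+\frac12|q|^2}{|z|^4}\,|\eta|^2\,dz\le2\|Q_t\eta\|\,\||z|^{-1}\eta\| . \tag{8.3}$$
This proves (8.1) when $\lambda\ge2$.

For $\lambda=1$, write $\eta=\eta_{\upsilon_0}$, where $\upsilon\mapsto\eta_\upsilon$ is an equivariant linear map on $\mathbb C^4$. Rotate (8.3) by $h\in\mathrm{Spin}(5)$. The right side is unchanged, while $\eta$ and $x_3$ on the left become $\eta_{h\upsilon_0}$ and $x\cdot he_3$. For each $z$,
$$\int\big(|x\cdot he_3|^2+\tfrac12|q|^2\big)\,|\eta_{h\upsilon_0}(z)|^2\,dh\ \ge\ C^{-1}|z|^2\int|\eta_{h\upsilon_0}(z)|^2\,dh .$$
Indeed, a product of two nonzero, nonnegative, real analytic functions of $h$ has positive integral. A uniform constant follows from the compactness of the unit spheres in $V$ and $\operatorname{Hom}(\mathbb C^4,\mathcal F)$. Averaging (8.3) over $h$ now gives (8.1).

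The component of an even $\Phi$ orthogonal to $\ker Q_t$ is a limit of vectors $Q_t\eta$, with $\eta$ odd and in the core. By (8.1),
$$|\langle\Phi,Q_t\eta\rangle|\le C\||z|Q_t\Phi\|\,\|Q_t\eta\| .$$
This proves (8.2). ∎

*Proof of Theorem 4.3.* Let $\chi$ be a radial cutoff equal to one near the origin.

We first recall why $J=0$ on $\mathcal K$, following [SS3, HH]. Let $\Psi\in\mathcal K$ have degree $m$, and take $\Omega=\Omega_{45}$. The expectation in $\Psi$ of $\operatorname{Av}\{Q_1,\chi(z/M)c(\Xi z)\}$ is zero. The term containing the derivative of $\chi$ is uniformly bounded and supported where $|z|\sim M$. Letting $M\to\infty$ and using Lemma 2.2, we get $m\|\Psi\|^2=0$.

For $\Psi\in\mathcal K$, let $\Psi^{(t)}\in\ker Q_t$ be its unitary dilate. This concentrates at the origin as $t\to\infty$. Hence $(1-\chi)\Psi^{(t)}\to0$ and $D_t(\chi\Psi^{(t)})\to0$. By Theorem 3.4(2), the sequence $(\Psi^{(t)})$ defines an element of $\mathcal Z^0$, and its measure is supported at the origin. We obtain an isometry $\mathcal K\to\mathcal B^0$. In particular, $\mathcal K$ is finite dimensional.

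Conversely, let $(\Psi_t)\in\mathcal B^0$, with $\Psi_t\in\ker D_t$. The second identity in (3.2) gives
$$\||q|\Psi_t\|^2=2\||x_4|\Psi_t\|^2+2\||x_5|\Psi_t\|^2\to0 .$$
Thus $\||z|\Psi_t\|\to0$, and so $(1-\chi)\Psi_t\to0$. Since $Q_t\Psi_t=-c(\Gamma_{I\epsilon}\nabla f)\Psi_t$, we have
$$\||z|Q_t(\chi\Psi_t)\|\le C\||z|\Psi_t\|\to0 .$$
By (8.2), $\Psi_t$ differs by $o(1)$ from the dilate of some $\Phi_t\in\mathcal K$. The sequence $\Phi_t$ is bounded in a finite dimensional space, so it converges along the ultrafilter. Its limit is mapped to $(\Psi_t)$. Hence the isometry is onto. ∎
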